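\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor={black},citecolor={blue},urlcolor={black}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cs}{\Upsilon}
\newcommand{\cP}{\mathscr P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
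\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Interacting Brownian motions as a gradient flow]{Interacting Brownian motions as a gradient flow\\ on configuration space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an infinite system of Brownian particles in $\R^2$ or $\R^3$, interacting through a superstable $C^2$ pair potential of finite range, is the gradient flow of the specific free energy for the transport distance between translation invariant point processes. This holds at every temperature and density, although the curvature is unbounded below. We obtain the exact rate of dissipation of the free energy. We also prove uniqueness of the flow and convergence of the Jordan--Kinderlehrer--Otto scheme, in dimension three under a sixth moment condition on the initial law.
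\end{abstract}

\maketitle

\section{Introduction}

A state of infinitely many indistinguishable particles in $\R^d$ is a point of the configuration space
\[
\cs=\Big\{\gamma=\sum_i\delta_{x_i}\ :\ \gamma(K)<\infty\text{ for all bounded }K\subset\R^d\Big\}\;.
\]
{\sc Albeverio--Kondratiev--R\"ockner} \cite{AKR98} gave $\cs$ a Riemannian structure. Its volume is the Poisson measure $\pi$, and its Brownian motion consists of independent particles. {\sc Erbar--Huesmann} \cite{EH15} proved that lower Ricci bounds pass from the base space to $\cs$. They deduced that independent particles follow the Wasserstein gradient flow of the entropy, which is the theorem of {\sc Jordan--Kinderlehrer--Otto} \cite{JKO} for infinitely many particles. They posed the problem of including interactions.

This article solves that problem for the classical model of {\sc Lang} \cite{La77},
\begin{align}\label{eq:sde}
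\mathrm dX^i_t=b(X^i_t,\gamma_t)\dd t+\sqrt2\dd B^i_t\;,\qquad
b(x,\gamma)=-\sum_{y\in\gamma}\nabla V(x-y)\;,
\end{align}
where $\gamma_t=\sum_{i\in\N}\delta_{X^i_t}$. Throughout, $d\in\{2,3\}$ and $V\in C^2(\R^d)$ is even, compactly supported and \emph{superstable} \cite{Ru70}. With $Q=[0,1)^d$, this means that there are $A,A'>0$ such that all finite configurations satisfy
\begin{align}\label{eq:superstable}
H(\gamma):=\frac12\sum_{x\neq y}V(x-y)~\geq~A\sum_{z\in\Z^d}\gamma(Q+z)^2-A'\gamma(\R^d)\;.
\end{align}
Every $V\geq0$ with $V(0)>0$ is superstable, and attractive parts are allowed. The class is invariant under dilations and positive multiples. We may therefore set the density and the temperature equal to one.

Two features of \cite{EH15} have to be given up. The first is the curvature bound: for each of these potentials Bochner's inequality fails with every constant (Proposition \ref{prop:nobochner}). The second is the reference measure. A translation invariant law that differs from an ergodic Gibbs measure has infinite entropy relative to it. To describe a gas that is out of equilibrium everywhere, one must count entropy, energy and transport cost per unit volume.

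Let $\cP$ be the set of translation invariant probability measures $P$ on $\cs$ with $\E_P\gamma(Q)=1$. Put $m_p(P)=\E_P[\gamma(Q)^p]$ and $\Lambda_L=[0,L)^d$. The \emph{specific free energy} is $\cF=\cS+\cH$, where
\begin{align*}
\cS(P)=\lim_{L\to\infty}L^{-d}\ent(P_{\Lambda_L}|\pi_{\Lambda_L})\;,\qquad
\cH(P)=\frac12\,\E_P\sum_{x\in\gamma\cap Q}\ \sum_{y\neq x}V(x-y)\;,
\end{align*}
and $\cH(P)=\infty$ if $m_2(P)=\infty$. A \emph{matching} of $P,P'\in\cP$ is a point process $\eta$ on $\R^d\times\R^d$ whose law is invariant under diagonal translations and whose two projections have the laws $P$ and $P'$. Following {\sc Erbar--Huesmann--Jalowy--M\"uller} \cite{EHJM}, we set
\begin{align*}
\cW^2(P,P')=\inf_\eta\ \E\sum_{(x,y)\in\eta,\ x\in Q}|x-y|^2\;.
\end{align*}
We write $|\dot P_t|$ for the metric speed of a curve with respect to $\cW$. The \emph{slope} of $\cF$ and its relaxation \cite{AGS08} are
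\begin{align*}
|\partial\cF|(P)&=\limsup_{\cW(P',P)\to0}\frac{(\cF(P)-\cF(P'))^+}{\cW(P,P')}\;,\\
|\partial^-\cF|(P)&=\inf\Big\{\liminf_k|\partial\cF|(P_k)\ :\ P_k\to P\text{ weakly},\ \sup_k\cF(P_k)<\infty\Big\}\;.
\end{align*}
Finally, let $\norm{\xi}_P^2=\E_P\sum_{x\in\gamma\cap Q}|\xi(x,\gamma)|^2$. The \emph{Fisher information} is $\cI(P)=\norm{b-w}^2_P$, where $w$ is the logarithmic derivative of $P$ (see Section \ref{sec:fisher}).

By a \emph{solution} on $[0,T]$ we mean a weak solution of \eqref{eq:sde} whose unordered family of trajectories has a translation invariant law, and which has finite energy and action. The latter means that the laws $P_t\in\cP$ of $\gamma_t$ satisfy $\sup_tm_2(P_t)<\infty$ and $\int_0^T\norm b^2_{P_t}\dd t<\infty$. Consider the following properties of a curve $(P_t)_{t\in[0,T]}$ in $\cP$ with $\cF(P_0)<\infty$.

\begin{itemize}
\item[(SDE)] \emph{Particle dynamics:} there is a solution such that $\gamma_t$ has law $P_t$ for all $t$.
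\item[(EDI)] \emph{Energy dissipation inequality:} the curve is absolutely continuous for $\cW$, and for all $t$
\begin{align*}
\cF(P_t)+\frac12\int_0^t\Big(|\dot P_s|^2+\cI(P_s)\Big)\dd s~\leq~\cF(P_0)\;.
\end{align*}
\item[(MS)] \emph{Maximal slope:} the same holds with $|\partial^-\cF|^2$ in place of $\cI$.
\item[(JKO)] \emph{Minimizing movement:} along some sequence $\tau\to0$ we have $P^\tau_{\lceil t/\tau\rceil}\to P_t$ weakly for all $t$, where $P^\tau_0=P_0$ and
\begin{align}\label{eq:jko}
P^\tau_k\in\operatorname*{argmin}_{P\in\cP}\Big\{\cF(P)+\frac1{2\tau}\cW^2(P,P^\tau_{k-1})\Big\}\;.
\end{align}
\end{itemize}

The last two properties refer only to the functional $\cF$ and the distance $\cW$, together with weak convergence. Our first result says that these data produce the particle system.

\begin{theorem}\label{thm:main}
For every $P_0\in\cP$ with $\cF(P_0)<\infty$ there is a curve starting at $P_0$ that satisfies {\rm(JKO)}. For every curve starting at $P_0$,
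\begin{align*}
{\rm(JKO)}~\Longrightarrow~{\rm(MS)}~\Longrightarrow~{\rm(EDI)}~\Longleftrightarrow~{\rm(SDE)}\;.
\end{align*}
If {\rm(SDE)} holds, then $t\mapsto\cF(P_t)$ is absolutely continuous and
\begin{align}\label{eq:debruijn}
-\frac{\mathrm d}{\mathrm dt}\cF(P_t)~=~\cI(P_t)~=~|\dot P_t|^2\qquad\text{for a.e. }t\;.
\end{align}
\end{theorem}

Uniqueness of a gradient flow usually comes from convexity. Here it comes from the finite speed at which disturbances travel through the gas.

\begin{theorem}\label{thm:unique}
Let $\cF(P_0)<\infty$. If $d=3$, assume also that $m_6(P_0)<\infty$. Then the solution with initial law $P_0$ is strong, pathwise unique and unique in law. The four properties above are equivalent for curves starting at $P_0$, and exactly one curve has them. For any choice of minimizers in \eqref{eq:jko} and every $t$,
\begin{align*}
P^\tau_{\lceil t/\tau\rceil}\to P_t\ \text{ weakly}\qquad\text{and}\qquad\cF\big(P^\tau_{\lceil t/\tau\rceil}\big)\to\cF(P_t)\qquad\text{as }\tau\to0\;.
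\end{align*}
Moreover, $|\partial^-\cF|^2(P_t)=\cI(P_t)$ for a.e.\ $t$.
\end{theorem}

Recall that $P$ is a \emph{canonical Gibbs measure} if the following holds for every cube. Given the outside configuration and the number of particles inside, these particles have a density proportional to the Boltzmann factor.

\begin{corollary}\label{cor:longtime}
Let $(P_t)_{t\geq0}$ satisfy {\rm(SDE)} on every interval $[0,T]$, with $\cF(P_0)<\infty$. Then $\cW(P_0,P_t)=o(\sqrt t)$ as $t\to\infty$. The curve is weakly relatively compact, and all its limit points as $t\to\infty$ are canonical Gibbs measures.
\end{corollary}

The main step is a chain rule for $\cF$ along arbitrary curves of finite action and integrable Fisher information. Differentiating the free energy in a box leaves fluxes through the boundary which these quantities do not control. We instead realize the curve by a system of diffusing particles. For the entropy of such a system there is an upper bound that survives the infinite volume limit. Applying it also to the curve run backwards turns it into an identity. The square of the energy flux is cubic in the local density, while the energy is only quadratic. We control it with an energy weighted by $(1+|x|^2/\ell^2)^{-2}$. The same weighted energy gives the density bound behind Theorem \ref{thm:unique}.

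\begin{remark}
The assumption $d\geq2$ excludes collisions, and $d\leq3$ makes the weight integrable. We do not know whether the sixth moment can be dropped in Theorem \ref{thm:unique}. Singular and long range potentials, such as the Lennard-Jones and Coulomb potentials, are not covered.
\end{remark}

\subsection*{Connection to the literature}
For $V=0$, the gradient flow of the specific entropy was identified in \cite{EHJM} through an evolution variational inequality. For interacting diffusing particles, the earlier results known to us are one-dimensional and use convexity of the interaction between ordered particles. {\sc Suzuki} \cite{Su25a,Su25b} proved curvature bounds and gradient flow properties for infinite Dyson Brownian motions, with the entropy taken relative to the reversible measure. Convexity of the specific free energy of logarithmic and Riesz gases on the line is studied in \cite{EHL21,HM25}. {\sc Herry--Lebl\'e} \cite{HL25} treat the infinite volume free energy of continuous spins on a lattice, where the Hessian of the interaction is bounded. For birth and death dynamics, see the transport geometry of {\sc Erbar--Huesmann--Stange} \cite{EHS26} and the dissipation identity of \cite{JKSZ}. To our knowledge, Theorems \ref{thm:main} and \ref{thm:unique} are the first results of this type for the specific free energy of interacting particles diffusing in more than one dimension.

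{\sc Fritz} \cite{Fr87} constructed the dynamics \eqref{eq:sde} for $d\leq4$ from configurations whose local energy has at most logarithmic fluctuations. Our initial laws need not be carried by such configurations. Weighted energies as Lyapunov functions go back to {\sc Fritz--Dobrushin} \cite{FD77}, and the comparison with finite systems to {\sc Lanford} \cite{La68}. The free energy method for identifying limit points is due to {\sc Holley} \cite{Ho71}; for invariant laws of \eqref{eq:sde} see \cite{FRZ98}. Our entropy estimate is a one-sided form of {\sc F\"ollmer}'s time reversal identity \cite{Fo85,FW86}. For finite dimensional diffusions, the relation between the defect in (EDI) and the cost of changing the drift is known from large deviations \cite{DG87,ADPZ}. Beyond standard facts, we use two results without proof: the compactness theorem for minimizing movements \cite{AGS08} and {\sc Trevisan}'s superposition principle \cite{Tr14}.

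\subsection*{Outline}
Section \ref{sec:prelim} sets up the calculus for translation invariant laws. In Section \ref{sec:OT} we construct velocity fields and bound the slope from below. Section \ref{sec:chain} contains the chain rule and the proof of Theorem \ref{thm:main}. Theorem \ref{thm:unique} and Corollary \ref{cor:longtime} are proved in Section \ref{sec:unique}. The Appendix constructs the particle system attached to a curve.

\section{Preliminaries}\label{sec:prelim}

\subsection{Translation invariant point processes}

We give $\cs$ the vague topology and $\cP$ the corresponding weak topology. Sums over $x\in\gamma$ count multiplicities, and $x\neq y$ means that $x$ and $y$ are different particles. Balls $B(x,r)$ are open. Fix $r\geq2$ such that $\supp V\subset B(0,r-1)$, and put
\[
n(x)=n(x,\gamma)=\gamma(B(x,r))\;.
\]
The sums $\sum_{x\in\gamma}n(x)$ and $\sum_z\gamma(Q+z)^2$ are comparable. Hence \eqref{eq:superstable} gives $c>0$ such that
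\begin{align}\label{eq:ss}
H(\gamma)+A'\gamma(\R^d)~\geq~c\sum_{x\in\gamma}n(x)\qquad\text{for finite }\gamma\;.
\end{align}
Constants $c,C>0$ may change from line to line.

A function $g(x,\gamma)$, defined for $x\in\gamma$, is \emph{covariant} if it is unchanged when $x$ and $\gamma$ are translated together. For such $g$ and $P\in\cP$ we write
\[
\ip g_P=\E_P\sum_{x\in\gamma\cap Q}g(x,\gamma)\;.
\]
This is the expectation under the Palm measure. Note that $\ip n_P\leq Cm_2(P)$. The covariant vector fields with $\norm\xi_P^2=\ip{|\xi|^2}_P<\infty$ form a Hilbert space $L^2(P)$. Along a weakly continuous curve, $L^2(\mathrm dt\,P_t)$ is the space of jointly measurable covariant fields with $\int_0^T\norm{\xi_t}^2_{P_t}\dd t<\infty$. We omit the index $P$ when it is clear.

We use two standard consequences of translation invariance. \emph{Campbell's formula} states that
\begin{align}\label{eq:campbell}
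\E_P\sum_{x\in\gamma}G(x,\gamma)=\ip{\bar G}_P\;,\qquad\bar G(x,\gamma)=\int G(x+z,\gamma+z)\dd z\;,
\end{align}
where $\gamma+z$ is the translate of $\gamma$. It also holds for points carrying marks. The \emph{mass transport principle} concerns random families of pairs $(x_i,y_i)$ with marks $g_i\geq0$ whose law is invariant under diagonal translations. It states that
\begin{align}\label{eq:mtp}
\E\sum_{i:\,x_i\in Q}g_i=\E\sum_{i:\,y_i\in Q}g_i\;.
\end{align}

Since $\pi$ is independent over disjoint sets, the entropy $\ent(P_\Lambda|\pi_\Lambda)$ of the restriction to $\Lambda$ is superadditive in $\Lambda$. So the limit defining $\cS$ exists and equals the supremum over $L$. The next lemma is classical, compare \cite{Ge94}.

\begin{lemma}\label{lem:compact}
We have $\cF\geq\cS+Am_2-A'$. The sets $\{P\in\cP:\cF(P)\leq M\}$ are weakly compact.
\end{lemma}

\begin{proof}
If $m_2(P)<\infty$, Campbell's formula gives
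\begin{align}\label{eq:boxenergy}
\big|L^{-d}\,\E_PH(\gamma_{\Lambda_L})-\cH(P)\big|~\leq~Cm_2(P)/L\;.
\end{align}
With \eqref{eq:superstable} this proves the first claim. Let $\cF(P_k)\leq M$. Then $m_2(P_k)$ is bounded, so a subsequence converges weakly to some $P\in\cP$ with $m_2(P)<\infty$. Restriction to $\Lambda_L$ is continuous at $P$-a.e.\ configuration. Therefore $\cS(P)\leq\liminf\cS(P_k)$. Fatou's lemma for the non-negative function $H(\gamma_{\Lambda_L})+A'\gamma(\Lambda_L)$ and \eqref{eq:boxenergy} give $\cH(P)\leq\liminf\cH(P_k)+C/L$ for every $L$.
\end{proof}

\subsection{Differentiable structure}

A \emph{cylinder function} has the form $f(\gamma)=\Phi(\gamma(\psi_1),\dots,\gamma(\psi_k))$, where $\Phi\in C_b^\infty(\R^k)$, $\psi_j\in C_c^\infty(\R^d)$ and $\gamma(\psi)=\int\psi\dd\gamma$. These functions determine weak convergence. We write $\nabla_x$ and $\Delta_x$ for derivatives in the position of the particle $x\in\gamma$, and $\Delta^\cs=\sum_x\Delta_x$. The generator of \eqref{eq:sde} is $\Delta^\cs+\sum_xb(x,\gamma)\cdot\nabla_x$. Its carr\'e du champ operators are $\Gamma(f)=\sum_x|\nabla_xf|^2$ and
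\begin{align*}
\Gamma_2(f)=\sum_{x,y}|\nabla_x\nabla_yf|^2+\frac12\sum_{x\neq y}\Hess V(x-y)\big[\nabla_xf-\nabla_yf,\nabla_xf-\nabla_yf\big]\;.
\end{align*}

\begin{proposition}\label{prop:nobochner}
For every $K\in\R$ there is a cylinder function $f$ such that $\Gamma_2(f)<K\,\Gamma(f)$ on a non-empty open subset of $\cs$.
\end{proposition}

\begin{proof}
As $V\neq0$ has compact support, it is not convex. So there are $z\neq0$ and a unit vector $u$ with $\Hess V(z)[u,u]<0$. Choose $\psi\in C_c^\infty$ with $\nabla\psi=u$ near $0$ and $\psi=0$ near $z$. Consider configurations with $k$ points close to $0$, $k$ points close to $z$, and no other points in a large ball. Let $f$ agree with $\gamma(\psi)$ on this open set. There $\Gamma(f)=k$ and $\Gamma_2(f)\leq-ck^2$.
\end{proof}

For a covariant vector field $\xi$, let $\dv\xi(x,\gamma)$ be its divergence in the position of the particle $x$, the other particles being fixed. We call $\xi$ \emph{regular} if there is $\rho\geq r$, its \emph{range}, such that
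\begin{itemize}
\item $\xi$ is bounded and depends only on $x$ and the points of $\gamma$ in $B(x,\rho)$,
\item $(x_1,\dots,x_k)\mapsto\xi(x_1,\sum_i\delta_{x_i})$ is $C^1$ for every $k$,
\item $|\dv\xi(x,\gamma)|\leq C\gamma(B(x,\rho))$.
\end{itemize}
For a cylinder function $f$, let $Df=\bar G$ with $G(x,\gamma)=\nabla_xf(\gamma)$. This is a regular field, and \eqref{eq:campbell} gives
\begin{align}\label{eq:Df}
\ip{v\cdot Df}_P=\E_P\sum_xv(x,\gamma)\cdot\nabla_xf\;,\qquad\ip{\dv Df}_P=\E_P\Delta^\cs f
\end{align}
for $v\in L^2(P)$.

A \emph{test field} is a regular field that vanishes whenever $\gamma(B(x,1))$ exceeds some constant. Thus a unit cube contains a bounded number of particles at which a given test field or its divergence is non-zero. To produce test fields, fix $\zeta\in C_c^\infty(B(0,r);[0,1])$ with $\zeta=1$ on $B(0,r-1)$. Fix also a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put
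\[
N(x,\gamma)=\sum_{y\in\gamma}\zeta(x-y)\;,\qquad\chi_K=\chi(N/K)\quad(K\geq1)\;.
\]
Since $|\nabla_xN|\leq Cn$, the product $\chi_K\xi$ is a test field for every regular $\xi$. A \emph{step field} is a function of time that equals a test field on each of finitely many intervals partitioning $[0,T]$.

\begin{lemma}\label{lem:test}
\begin{enumerate}[(i)]
\item For a test field $\xi$, the functions $\ip{\dv\xi}_P$ and $\ip{b\cdot\xi}_P$ are bounded and continuous in $P\in\cP$. So is $\norm\xi_P$ for a regular field $\xi$.
\item There is a countable set of test fields that is dense in $L^2(P)$ for every $P\in\cP$. Step fields are dense in $L^2(\mathrm dt\,P_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $g$ be $\dv\xi$, $b\cdot\xi$ or $|\xi|^2$. Then $\ip g_P=\E_P\sum_x\theta(x)g(x,\gamma)$ for $\theta\in C_c(\R^d)$ with integral one. The sum is continuous in $\gamma$ and bounded by $C\gamma(B)$ for some ball $B$. Along a convergent sequence in $\cP$, the variable $\gamma(B)$ converges in law and keeps its mean. Hence it is uniformly integrable.

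(ii) Take a countable algebra over $\mathbb Q$ of cylinder functions that contains $1$ and generates the Borel sets. The fields whose components are such functions, evaluated at the translate $\gamma-x$, are regular. They are dense by the monotone class theorem. Multiply them by $\chi_K$, $K\in\N$. The same argument applies in space-time.
\end{proof}

\subsection{Fisher information}\label{sec:fisher}

For $P\in\cP$ we define
\begin{align*}
\cI(P)=\sup\big\{\ip{2\dv\xi+2b\cdot\xi-|\xi|^2}_P\ :\ \xi\text{ a test field}\big\}\;.
\end{align*}
By Lemma \ref{lem:test}, $\cI$ is lower semicontinuous. Since $\cP$ is separable and metrizable, one countable set of test fields gives the supremum for all $P$.

The trivial bound $|b|\leq Cn$ puts $b$ in $L^2(P)$ only under a third moment condition. Finite Fisher information replaces that condition.

\begin{lemma}\label{lem:fisher}
Let $m_2(P)$ and $\cI(P)$ be finite. Then $\norm b^2_P\leq\cI(P)+Cm_2(P)$. There is a unique $w\in L^2(P)$ such that
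\begin{align}\label{eq:ibp}
\ip{\dv\xi}_P=-\ip{w\cdot\xi}_P
\end{align}
for all regular fields $\xi$. This identity also holds for $\xi=b$, and $\cI(P)=\norm{b-w}_P^2$.
\end{lemma}

\begin{proof}
Since $|b|\leq CN$, the field $\chi_Kb$ is a test field. Its divergence
\[
\chi_K\dv b+K^{-1}\chi'(N/K)\,b\cdot\nabla_xN
\]
is bounded by $Cn$ uniformly in $K$. Therefore
\[
\ip{\chi_K|b|^2}~\leq~\ip{(2\chi_K-\chi_K^2)|b|^2}~\leq~\cI(P)+Cm_2(P)\;,
\]
and $K\to\infty$ gives the first claim. By the Riesz theorem there is a unique $u\in L^2(P)$ with $\ip{\dv\xi+b\cdot\xi}=\ip{u\cdot\xi}$ for all test fields, and $\norm u^2=\cI(P)$. Put $w=b-u$. If $\xi$ is regular or $\xi=b$, apply \eqref{eq:ibp} to $\chi_K\xi$ and use dominated convergence.
\end{proof}

We call $w$ the \emph{logarithmic derivative} of $P$. Along a weakly continuous curve it can be chosen jointly measurable, by orthonormalizing the countable set of Lemma \ref{lem:test}(ii) in each $L^2(P_t)$.

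\section{Optimal transport of translation invariant laws}\label{sec:OT}

\subsection{Distance and velocity fields}

The basic properties of $\cW$ go back to \cite{EHJM}. We include the short arguments for those we need.

\begin{lemma}\label{lem:W}
$\cW$ is weakly lower semicontinuous, and it is an extended distance on $\{\cF<\infty\}$. For every cylinder function $f$,
\begin{align}\label{eq:lip}
|\E_{P'}f-\E_Pf|&\leq\sup|Df|\cdot\cW(P,P')\;,\\\label{eq:loclip}
|\E_{P'}f-\E_Pf|&\leq\big(\norm{Df}_P+o(1)\big)\,\cW(P,P')\qquad\text{as }\cW(P,P')\to0\;.
\end{align}
\end{lemma}

\begin{proof}
A sequence of matchings is tight. If the costs are bounded, the expected number of pairs with one end in $Q$ and length at least $R$ is at most $C/R^2$. So the projections pass to the limit, and Fatou's lemma gives lower semicontinuity. Symmetry follows from \eqref{eq:mtp}. For the triangle inequality, take two matchings to be conditionally independent given their common configuration. This configuration is simple because its entropy is finite. Compose the matchings, and use \eqref{eq:mtp} and Minkowski's inequality.

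Let $\eta$ be a matching of $P$ and $P'$ with finite cost $\kappa^2$. Put $x_s=(1-s)x+sy$ and $\gamma_s=\sum_{(x,y)\in\eta}\delta_{x_s}$, with law $P^s\in\cP$. By Campbell's formula, finitely many segments $[x,y]$ meet a given bounded set, and
\begin{align*}
|\E_{P'}f-\E_Pf|=\Big|\int_0^1\E\sum_{x_s\in Q}Df(x_s,\gamma_s)\cdot(y-x)\dd s\Big|~\leq~\kappa\int_0^1\norm{Df}_{P^s}\dd s\;.
\end{align*}
This proves \eqref{eq:lip}, so $\cW$ separates points. It also shows that $P^s\to P$ weakly, uniformly in $s$, as $\kappa\to0$. Now \eqref{eq:loclip} follows from Lemma \ref{lem:test}.
\end{proof}

A \emph{velocity field} of a weakly continuous curve $(P_t)$ is an element $v\in L^2(\mathrm dt\,P_t)$ such that for all cylinder functions $f$ and all $t$
\begin{align}\label{eq:ce}
\E_{P_t}f-\E_{P_0}f=\int_0^t\ip{v_s\cdot Df}_{P_s}\dd s\;.
\end{align}

\begin{lemma}\label{lem:velocity}
An absolutely continuous curve in $\{\cF<\infty\}$ with $\int_0^T|\dot P_t|^2\dd t<\infty$ has a velocity field with $\int_0^T\norm{v_t}^2\dd t\leq\int_0^T|\dot P_t|^2\dd t$.
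\end{lemma}

\begin{proof}
We use the duality argument of \cite[Thm.~8.3.1]{AGS08}. By Lemma \ref{lem:W}, the curve is weakly continuous and $t\mapsto\E_{P_t}f$ is absolutely continuous, with derivative bounded by $|\dot P_t|\,\norm{Df}_{P_t}$. For step functions $t\mapsto f_t$ with values in the cylinder functions, this gives
\[
\Big|\int_0^T\frac{\mathrm d}{\mathrm ds}\Big|_{s=t}\E_{P_s}f_t\dd t\Big|^2~\leq~\int_0^T|\dot P_t|^2\dd t\int_0^T\norm{Df_t}^2_{P_t}\dd t\;.
\]
The integral on the left is thus a bounded linear functional of $(Df_t)\in L^2(\mathrm dt\,P_t)$. The Riesz theorem provides $v$.
\end{proof}

\subsection{Slope and minimizing movements}

\begin{proposition}\label{prop:slope}
If $\cF(P)<\infty$, then $\cI(P)\leq|\partial^-\cF|^2(P)$.
\end{proposition}

\begin{proof}
Since $\cI$ is lower semicontinuous, it is enough to show $\cI\leq|\partial\cF|^2$. Let $\xi$ be a test field of range $\rho$ and put $\Lambda=\Lambda_L$. Let $\theta\in C_c^\infty(\Lambda;[0,1])$ be supported at distance more than $\rho$ from $\partial\Lambda$. For each $k$, the field $(\theta(x_i)\xi(x_i,\gamma))_{i\leq k}$ generates a flow $\Psi_s$ of diffeomorphisms of $\Lambda^k$ that commutes with permutations. Its Jacobian $J_s$ satisfies
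\[
\log J_s(\gamma)=\int_0^s\sum_{x\in\Psi_u\gamma}\dv(\theta\xi)(x,\Psi_u\gamma)\dd u\;.
\]
Tile $\R^d$ by translates of $\Lambda$, with a uniformly distributed offset independent of $\gamma$, and apply $\Psi_s$ in every tile. This defines a law $P^s\in\cP$ and a matching of $P$ and $P^s$.

Given the offset, the entropy of the new configuration in a cube made of $j^d$ tiles is $\ent(P_{\Lambda_{jL}}|\pi_{\Lambda_{jL}})-j^d\,\E_P\log J_s(\gamma_\Lambda)$. One such cube contains $\Lambda_{(j-1)L}$. Entropy is monotone in the domain and convex, so
\[
\cS(P^s)\leq\cS(P)-L^{-d}\,\E_P\log J_s(\gamma_\Lambda)\;.
\]
The interaction between different tiles does not change. Hence
\[
\cH(P^s)=\cH(P)+L^{-d}\,\E_P\big[H(\Psi_s\gamma_\Lambda)-H(\gamma_\Lambda)\big]\;.
\]
The $s$-derivatives of both integrands are continuous and bounded by $C\gamma(\Lambda)^2$. Dominated convergence, Campbell's formula and $\int\nabla\theta=0$ give, as $s\downarrow0$,
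\[
\cF(P)-\cF(P^s)\geq sL^{-d}\int\theta\dd x\ \ip{\dv\xi+b\cdot\xi}_P+o(s)\;.
\]
The matching shows that $\cW(P,P^s)\leq s\norm\xi_P+o(s)$. Let $s\to0$, and then $L\to\infty$ with $L^{-d}\int\theta\to1$. We obtain $\ip{\dv\xi+b\cdot\xi}_P\leq|\partial\cF|(P)\,\norm\xi_P$, as required.
\end{proof}

\begin{proposition}\label{prop:mm}
Let $\cF(P_0)<\infty$. Then the minimizers in \eqref{eq:jko} exist. Every sequence $\tau\to0$ has a subsequence along which $P^\tau_{\lceil t/\tau\rceil}$ converges weakly for all $t$. Every such limit $(P_t)$ is absolutely continuous, and along the subsequence
\begin{align}\label{eq:mm}
\limsup\cF\big(P^\tau_{\lceil t/\tau\rceil}\big)+\frac12\int_0^t\Big(|\dot P_s|^2+|\partial^-\cF|^2(P_s)\Big)\dd s~\leq~\cF(P_0)\;.
\end{align}
\end{proposition}

\begin{proof}
By \cite[Cor.~2.2.2, Lem.~3.2.2, Cor.~3.3.4]{AGS08}, these statements hold for a functional that is bounded below on a complete metric space, provided there is a weaker Hausdorff topology with the following properties. The distance and the functional are sequentially lower semicontinuous, and bounded subsets of sublevel sets are relatively sequentially compact.

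Apply this to the space $\{P:\cF(P)\leq\cF(P_0),\ \cW(P,P_0)<\infty\}$ with the weak topology. Lemmas \ref{lem:compact} and \ref{lem:W} give the required properties. The space is complete, because a Cauchy sequence has a weak limit point and converges to it by lower semicontinuity of $\cW$. Restriction to this space changes neither the scheme nor the slope, and it can only increase the relaxed slope.
\end{proof}

\section{The chain rule for the free energy}\label{sec:chain}

\subsection{Homogeneous diffusions}

We will study a curve through a particle system with a general drift.

\begin{definition}
A \emph{homogeneous diffusion} with drift $a$ consists of continuous adapted processes $X^i$ and independent Brownian motions $B^i$, $i\in\N$, on a filtered probability space, such that the following holds.
\begin{enumerate}[(i)]
\item The law of the unordered family of trajectories is translation invariant.
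\item The laws $P_t$ of $\gamma_t=\sum_i\delta_{X^i_t}$ lie in $\cP$, $\sup_tm_2(P_t)<\infty$, and $a\in L^2(\mathrm dt\,P_t)$.
\item $\mathrm dX^i_t=a^i_t\dd t+\sqrt2\dd B^i_t$ on $[0,T]$, where $a^i_t=a_t(X^i_t,\gamma_t)$.
\end{enumerate}
\end{definition}

Solutions of \eqref{eq:sde} are exactly the homogeneous diffusions with drift $b$.

\begin{lemma}\label{lem:visits}
In a homogeneous diffusion, the number of particles that visit $Q$ during $[0,T]$ has finite expectation. There is an a.s.\ finite random variable $Y$ such that $n(x,\gamma_t)\leq Y(1+|x|)^{7/2}$ for all $x$ and $t$.
\end{lemma}

\begin{proof}
By Campbell's formula, the expectation equals $\E\sum_{X_0^i\in Q}\vol(Q-X^i_{[0,T]})$. The curve $t\mapsto\int_0^ta^i_s\dd s$ is covered by at most $1+\int_0^T|a^i_t|\dd t$ closed unit balls. So the volume is at most
\[
C\Big(1+\int_0^T|a^i_t|\dd t\Big)\Big(1+\sup_t|B^i_t|\Big)^d\;.
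\]
The first claim follows from Cauchy--Schwarz and \eqref{eq:mtp}. If $A_z$ is the number of visitors of $Q+z$, then $\sum_{z\in\Z^d}(1+|z|)^{-7/2}A_z$ has finite expectation. This gives the second claim.
\end{proof}

In particular $(P_t)$ is weakly continuous. It\^o's formula applies to $C^2$ functions of the particles in a bounded set: apply it to the first $k$ particles and let $k\to\infty$. By \eqref{eq:Df}, every cylinder function satisfies
\begin{align}\label{eq:fp}
\E_{P_t}f-\E_{P_0}f=\int_0^t\ip{\dv Df+a_s\cdot Df}_{P_s}\dd s\;.
\end{align}
The following converse is proved in the Appendix.

\begin{lemma}\label{lem:super}
Let $(P_t)$ be weakly continuous with $\sup_t\cF(P_t)<\infty$. If \eqref{eq:fp} holds for some $a\in L^2(\mathrm dt\,P_t)$, then there is a homogeneous diffusion with drift $a$ and marginals $P_t$.
\end{lemma}

\subsection{Entropy estimate}

We begin in finite dimensions. In the next lemma, $\ent$ is the entropy of the law of a random variable relative to the uniform distribution.

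\begin{lemma}\label{lem:torus}
Let $\mathrm dX_t=a_t\dd t+\sqrt2\dd B_t$ on a flat torus, with $a$ progressively measurable and $\E\int_0^T|a_t|^2\dd t<\infty$. Let $t\mapsto\xi_t$ be a step function with values in the $C^1$ vector fields. Then
\[
\ent(X_T)\leq\ent(X_0)+\E\int_0^T\Big(\big|\xi_t(X_t)+\tfrac12a_t\big|^2+2\dv\xi_t(X_t)\Big)\dd t\;.
\]
\end{lemma}

\begin{proof}
Let $X^\eps_t=X_t+\eps Z$ with an independent standard Gaussian $Z$. Its density $p_t$ is smooth, bounded below and absolutely continuous in time. Put $s_t=\nabla\log p_t(X^\eps_t)$ and abbreviate $\xi=\xi_t(X_t^\eps)$. It\^o's formula and an integration by parts give
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\ent(X^\eps_t)=\E\big[a_t\cdot s_t-|s_t|^2\big]\leq\E\big[|\xi+\tfrac12a_t|^2-2\xi\cdot s_t\big]\;.
\end{align*}
The inequality is $|s_t-\xi-\frac12a_t|^2\geq0$. Moreover $\E[\xi\cdot s_t]=-\E\dv\xi_t(X^\eps_t)$. Integrate in time and let $\eps\to0$. At time $0$ use that convolution decreases entropy, and at time $T$ use lower semicontinuity.
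\end{proof}

The right-hand side no longer involves the densities at positive times. This is why the estimate passes to infinite volume.

\begin{proposition}\label{prop:entropy}
For every homogeneous diffusion and every step field $\xi$,
\begin{align}\label{eq:entropy}
\cS(P_T)\leq\cS(P_0)+\int_0^T\big\langle|\xi_t+\tfrac12a_t|^2+2\dv\xi_t\big\rangle_{P_t}\dd t\;.
\end{align}
\end{proposition}

\begin{proof}
We may assume $\cS(P_0)<\infty$. Let $\rho$ be a common range of the fields $\xi_t$, let $L>2\rho$ and $\Lambda=\Lambda_L$. Keep the particles with index in $J=\{i:X^i_0\in\Lambda\}$ and periodize them:
\[
\gamma^L_t=\sum_{i\in J}\ \sum_{z\in L\Z^d}\delta_{X^i_t+z}\;.
\]
Condition on $|J|=k$ and list these particles in a uniformly random order. Lemma \ref{lem:torus} applies on $(\R^d/L\Z^d)^k$ to the field $(\xi_t(x_i,\gamma^L))_{i\leq k}$. The entropy of a point process on the torus relative to $\pi$ is the sum of two terms: the relative entropy of the particle number, and the mean conditional entropy of the randomly ordered positions. The first term is constant in time. Let $S_L$ be the entropy of the law of $\gamma^L_T$ on $\Lambda$ relative to $\pi_\Lambda$. Summing over $k$, we get
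\begin{align}\label{eq:finite}
S_L\leq L^d\cS(P_0)+\int_0^T\E\sum_{i\in J}\Big(\big|\xi_t(X^i_t,\gamma^L_t)+\tfrac12a^i_t\big|^2+2\dv\xi_t(X^i_t,\gamma^L_t)\Big)\dd t\;.
\end{align}

Fix $t$. By Campbell's formula and dominated convergence, the expected number of $i\in J$ with $X^i_t\notin\Lambda$ is $o(L^d)$. It equals the expected number of $i\notin J$ with $X^i_t\in\Lambda$, because $\E\gamma_t(\Lambda)=\E|J|$. Hence $\E|\gamma^L_t-\gamma_t|(\Lambda)=o(L^d)$. By periodicity, a boundary layer of fixed width contributes $o(L^d)$ as well. So for every fixed $R$,
\begin{align}\label{eq:discrepancy}
\E|\gamma^L_t-\gamma_t|\big(\Lambda+B(0,R)\big)=o(L^d)\;.
\end{align}
Let $P^L_t\in\cP$ be the law of $\gamma^L_t$ seen from an independent uniform point of $\Lambda$. By \eqref{eq:discrepancy}, $P^L_t\to P_t$ weakly.

We now divide \eqref{eq:finite} by $L^d$ and let $L\to\infty$. The divergence term equals $2\ip{\dv\xi_t}_{P^L_t}$. By Lemma \ref{lem:test} it converges boundedly to $2\ip{\dv\xi_t}_{P_t}$. Next, a point at which $\gamma^L_t$ and $\gamma_t$ differ affects the test field $\xi_t$ at a bounded number of particles. Therefore
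\[
L^{-d}\,\E\sum_{i\in J}\big|\xi_t(X^i_t,\gamma^L_t)-\xi_t(X^i_t,\gamma_t)\big|^2\to0\;,
\]
boundedly in $t$. So we may replace $\gamma_t^L$ by $\gamma_t$ in the square. By \eqref{eq:mtp}, this term then equals $\ip{|\xi_t+\frac12a_t|^2}_{P_t}$.

Finally, let $L$ be a multiple of $\ell$ and cut the torus into cubes of side $\ell$ with a uniform offset. Superadditivity and convexity of the entropy give
\[
L^{-d}S_L\geq\ell^{-d}\ent\big((P^L_T)_{\Lambda_\ell}|\pi_{\Lambda_\ell}\big)\;.
\]
Lower semicontinuity, followed by $\ell\to\infty$, proves \eqref{eq:entropy}.
\end{proof}

\subsection{Energy balance}

For $z\in\R^d$ and $\ell\geq r$ put
\[
s(x)=(\ell^2+|x-z|^2)^{1/2}\;,\qquad\phi(x)=\ell^4/s(x)^4\;.
\]
Then $\phi\leq1$, and $\int\phi=c\ell^d$ is finite because $d\leq3$. Moreover,
\begin{align}\label{eq:slow}
|\nabla\phi(x)|+|\Delta\phi(x)|+\sup_{|y-x|\leq r}|\phi(y)-\phi(x)|~\leq~C\phi(x)/s(x)\;.
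\end{align}
On configurations with $\sum_x\phi(x)n(x)<\infty$ we define the \emph{weighted energy}
\[
E(\gamma)=\sum_{x\in\gamma}\phi(x)\Big(A'+\frac12\sum_{y\neq x}V(x-y)\Big)\;.
\]

\begin{lemma}\label{lem:weighted}
For $\ell$ large enough the following holds, with constants independent of $z$ and $\ell$.
\begin{enumerate}[(i)]
\item $c\sum_x\phi\,n\leq E\leq C\sum_x\phi\,n$.
\item $n(x)\leq C\ell^{-2}s(x)^2\sqrt E$ for all $x\in\R^d$.
\item $\nabla_xE=-\phi(x)b(x,\gamma)+e(x)$, where $\sum_x|e|^2/\phi\leq C\ell^{-2}E^{3/2}$.
\item $|\Delta^\cs E+\sum_x\phi\dv b|\leq CE/\ell$. In particular $|\Delta^\cs E|\leq CE$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The upper bound is clear. Apply \eqref{eq:ss} to the restriction of $\gamma$ to the ball $\{\phi>u\}$ and integrate over $u\in(0,1)$. This gives
\[
A'\sum_x\phi(x)+\frac12\sum_{x\neq y}\big(\phi(x)\wedge\phi(y)\big)V(x-y)~\geq~c\sum_{|x-y|<r}\phi(x)\wedge\phi(y)\;.
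\]
By \eqref{eq:slow}, replacing the minima by $\phi(x)$ costs at most $C\ell^{-1}\sum\phi\,n$.

(ii) Cover $B(x,r)$ by a bounded number of subsets of diameter less than $r$. One of them contains at least $c\,n(x)$ particles. Each such particle $y$ has $n(y)\geq c\,n(x)$ and $\phi(y)\geq c\,\phi(x)$. By (i), $\phi(x)n(x)^2\leq CE$.

(iii) Differentiation gives
\[
e(x)=\nabla\phi(x)\Big(A'+\frac12\sum_{y\neq x}V(x-y)\Big)+\frac12\sum_y\big(\phi(y)-\phi(x)\big)\nabla V(x-y)\;.
\]
So $|e|\leq C\phi\,n/s$, and $\sum|e|^2/\phi\leq C\sup(n/s^2)\sum\phi\,n$. Now use (i) and (ii).

(iv) The terms in which both derivatives fall on $V$ add up to $\sum_{x\neq y}\phi(x)\Delta V(x-y)=-\sum\phi\dv b$. The others are bounded by $C\ell^{-1}\sum\phi\,n$.
\end{proof}

\begin{lemma}\label{lem:ito}
Consider a homogeneous diffusion with $b\in L^2(\mathrm dt\,P_t)$. Then $E(\gamma_t)$ has a continuous modification $E_t$, and
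\[
\mathrm dE_t=\Big(\sum_xa_t\cdot\nabla_xE+\Delta^\cs E\Big)\dd t+\mathrm dM_t\;,
\]
where $M$ is a continuous local martingale with $\mathrm d[M]_t=2\sum_x|\nabla_xE|^2\dd t$.
\end{lemma}

\begin{proof}
Let $\theta\in C^\infty_c$ equal one near the origin, and define $E^R$ with the weight $\phi(x)\theta(x/R)$ in place of $\phi$. It\^o's formula holds for $E^R$. Uniformly in $R\geq1$, with constants depending on $z$ and $\ell$,
\[
|\nabla_xE^R|\leq C(1+|x|)^{-4}|b|+C(1+|x|)^{-5}n\;,\qquad|\Delta_xE^R|\leq C(1+|x|)^{-4}n\;.
\]
By Lemma \ref{lem:visits}, $(1+|x|)^{-5}n\leq(1+|x|)^{-13/4}\sqrt{Yn}$. So the summands in the drift and in the quadratic variation are dominated by
\[
C(1+Y)(1+|x|)^{-13/4}\big(n+|a|^2+|b|^2\big)\;.
\]
Since $13/4>d$, the sum over the particles is a.s.\ integrable in time. By dominated convergence, the right-hand side of It\^o's formula converges uniformly on $[0,T]$ in probability. For each fixed $t$, $E^R(\gamma_t)\to E(\gamma_t)$ in $L^1$.
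\end{proof}

\begin{proposition}\label{prop:energy}
For every homogeneous diffusion with $b\in L^2(\mathrm dt\,P_t)$,
\begin{align}\label{eq:energy}
\cH(P_T)-\cH(P_0)=-\int_0^T\ip{b\cdot a_t+\dv b}_{P_t}\dd t\;.
\end{align}
\end{proposition}

\begin{proof}
Take $z=0$ and put
\[
U_t=\frac{E_t}{\int\phi}\;,\qquad G_t=\frac1{\int\phi}\sum_{x\in\gamma_t}\phi\,(b\cdot a_t+\dv b)\;.
\]
Then $\E U_t=A'+\cH(P_t)$ and $\E G_t=\ip{b\cdot a_t+\dv b}_{P_t}$. Let $h$ be smooth with $0\leq h'\leq1$, $h(u)=u$ for $u\leq k$, and $h$ constant on $[k+1,\infty)$. We apply It\^o's formula to $h(U_t)$.

On $\{U_t\leq k+1\}$, Lemma \ref{lem:weighted}(iii) gives $\sum|e|^2/\phi\leq C_k\ell^{3d/2-2}$. Hence the martingale part is square integrable, and the term with $h''$ has expectation $O(\ell^{-d})$. By Cauchy--Schwarz, the term containing $a\cdot e$ contributes at most
\[
C_k\,\ell^{-d}\,\ell^{3d/4-1}\int_0^T\Big(\E\sum_x\phi|a_t|^2\Big)^{1/2}\dd t=O(\ell^{d/4-1})\;.
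\]
The error in Lemma \ref{lem:weighted}(iv) contributes $O(\ell^{-1})$. So for fixed $k$ and $\ell\to\infty$,
\begin{align}\label{eq:truncated}
\E h(U_T)-\E h(U_0)=-\E\int_0^Th'(U_t)G_t\dd t+o(1)\;.
\end{align}

Each of $U_0$, $U_T$ and $|G|$ is dominated by a convex combination of translates of one integrable random variable that does not depend on $\ell$. For $G$, integrability refers to $\mathrm dt\otimes\P$. These families are therefore uniformly integrable in $\ell$. Also $\P(U_t>k)\leq C/k$. Thus replacing $h$ by the identity in \eqref{eq:truncated} causes an error that tends to zero as $k\to\infty$, uniformly in $\ell$.
\end{proof}

\subsection{Gradient flows and solutions}

We can now combine the two parts of the free energy.

\begin{theorem}[Chain rule]\label{thm:chain}
Let $(P_t)$ be a weakly continuous curve with $\sup_t\cF(P_t)<\infty$ and $\int_0^T\cI(P_t)\dd t<\infty$. Let $v$ be a velocity field of the curve and $w_t$ the logarithmic derivative of $P_t$.
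\begin{enumerate}[(i)]
\item There is a homogeneous diffusion with marginals $P_t$ and drift $v+w$.
\item For all $t$ we have $\cF(P_t)-\cF(P_0)=\int_0^t\ip{(w_s-b)\cdot v_s}_{P_s}\dd s$.
\item The curve is absolutely continuous, and $|\dot P_t|\leq\norm{v_t}_{P_t}$ for a.e.\ $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Lemmas \ref{lem:compact} and \ref{lem:fisher}, $b$ and $w$ belong to $L^2(\mathrm dt\,P_t)$. By \eqref{eq:ibp}, equation \eqref{eq:ce} is \eqref{eq:fp} with $a=v+w$. Apply Lemma \ref{lem:super}.

(ii) We may take $t=T$. By \eqref{eq:ibp}, the integrand in \eqref{eq:entropy} equals $\ip{|\xi+\frac12a|^2-2w\cdot\xi}$. Let $\xi$ tend to $w-\frac12a$ in $L^2(\mathrm dt\,P_t)$. This gives
\[
\cS(P_T)-\cS(P_0)~\leq~\int_0^T\ip{w_t\cdot a_t-|w_t|^2}\dd t~=~\int_0^T\ip{w_t\cdot v_t}\dd t\;.
\]
The reversed curve $(P_{T-t})$ satisfies the same assumptions, with velocity field $-v_{T-t}$. The same argument applied to it gives the opposite inequality. So equality holds. For the energy, \eqref{eq:energy} and \eqref{eq:ibp} with $\xi=b$ give
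\[
\cH(P_T)-\cH(P_0)=-\int_0^T\ip{b\cdot v_t}\dd t\;.
\]

(iii) For $\eps>0$, the curve $(P_{u/\eps})_{u\leq\eps T}$ has the velocity field $\eps^{-1}v_{u/\eps}$. Take the diffusion given by (i) for this curve, and match the positions of each particle at the times $\eps s<\eps t$. Minkowski's inequality and \eqref{eq:mtp} give
\[
\cW(P_s,P_t)\leq\int_s^t\norm{v_u+\eps w_u}_{P_u}\dd u+\sqrt{2d\eps(t-s)}\;.
\]
Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence and the implication (JKO)$\Rightarrow$(MS) follow from Proposition \ref{prop:mm} and lower semicontinuity of $\cF$. Proposition \ref{prop:slope} gives (MS)$\Rightarrow$(EDI).

Assume (EDI). Since $\cF$ is bounded below, $|\dot P_t|^2$ and $\cI(P_t)$ are integrable. Also $\cF(P_t)\leq\cF(P_0)$. So Theorem \ref{thm:chain} applies to the velocity field of Lemma \ref{lem:velocity}. As $\cI(P_t)=\norm{w_t-b}^2$, it gives
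\begin{align}\nonumber
\frac12\int_0^T\norm{v_t+w_t-b}^2\dd t&=\cF(P_T)-\cF(P_0)+\frac12\int_0^T\Big(\norm{v_t}^2+\cI(P_t)\Big)\dd t\\\label{eq:square}
&\leq\cF(P_T)-\cF(P_0)+\frac12\int_0^T\Big(|\dot P_t|^2+\cI(P_t)\Big)\dd t~\leq~0\;.
\end{align}
Thus $v+w=b$, and the diffusion of Theorem \ref{thm:chain}(i) is a solution.

Conversely, assume (SDE). Estimate \eqref{eq:entropy} on $[0,t]$ with $\xi=0$ shows that $\cS(P_t)$ is bounded. Hence $\cF(P_t)$ is bounded. Since $\cS(P_T)\geq0$, estimate \eqref{eq:entropy} with $-\xi/4$ in place of $\xi$ gives
\[
\int_0^T\ip{2\dv\xi_t}\dd t~\leq~4\cS(P_0)+\int_0^T\norm{b-\tfrac12\xi_t}^2\dd t
\]
for all step fields. Now $|b-\frac12\xi|^2+2b\cdot\xi-|\xi|^2\leq\frac43|b|^2$. Therefore
\[
\int_0^T\ip{2\dv\xi_t+2b\cdot\xi_t-|\xi_t|^2}\dd t~\leq~4\cS(P_0)+\frac43\int_0^T\norm b^2\dd t\;.
\]
For a fixed test field the integrand is continuous in $t$, and countably many test fields determine $\cI$. So the supremum of the left-hand side is $\int_0^T\cI(P_t)\dd t$, which is thus finite. By \eqref{eq:fp} and Lemma \ref{lem:fisher}, $b-w$ is a velocity field. Theorem \ref{thm:chain} gives
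\[
\cF(P_t)-\cF(P_0)=-\int_0^t\cI(P_s)\dd s\;,\qquad|\dot P_t|^2\leq\cI(P_t)\;.
\]
This proves (EDI). The second line of \eqref{eq:square} is then non-negative, so $\int_0^T|\dot P_t|^2\dd t\geq\int_0^T\cI(P_t)\dd t$. This completes the proof of \eqref{eq:debruijn}.
\end{proof}

\section{Uniqueness and long time behaviour}\label{sec:unique}

\subsection{A bound on the density}

Where the density is at most $K$, disturbances travel at speed $O(K)$. Uniqueness therefore rests on sublinear growth of the density.

\begin{proposition}\label{prop:density}
Under the assumptions of Theorem \ref{thm:unique}, every solution with initial law $P_0$ satisfies
\[
\frac1R\ \sup_{t\leq T,\ |x|\leq R}n(x,\gamma_t)\to0\qquad\text{in probability as }R\to\infty\;.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:ito} with $a=b$. Put $D=\sum\phi|b|^2$ and $D'=\sum|e|^2/\phi$. By Lemma \ref{lem:weighted}, the drift of $E_t$ is at most $-\frac12D+\frac12D'+CE_t$, and $\mathrm d[M]_t\leq4(D+D')\dd t$. As long as $E_t\leq\ell^4$, we have $D'\leq CE_t$. So until $E_t$ reaches $\ell^4$,
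\[
E_t\leq E_0+C\int_0^tE_s\dd s+M_t-\tfrac18[M]_t\;.
\]
The supremum of $M-\frac18[M]$ exceeds $u$ with probability at most $\mathrm e^{-u/4}$. With $\delta=\frac13\mathrm e^{-CT}$, Gronwall's lemma gives
\begin{align}\label{eq:exit}
\P\Big(\sup_{t\leq T}E_t\geq\ell^4\Big)\leq\P(E_0>\delta\ell^4)+\mathrm e^{-\delta\ell^4/4}\;.
\end{align}

Let $p=d/(4-d)$. This is $1$ for $d=2$ and $3$ for $d=3$, so $m_{2p}(P_0)<\infty$ in both cases. The variable $\ell^{-d}E_0$ is at most a constant times a convex combination of the variables $\gamma_0(Q+z')^2$, $z'\in\Z^d$. By Jensen's inequality, its $p$-th power is uniformly integrable in $\ell$. The right-hand side of \eqref{eq:exit} is therefore $o(\ell^{-p(4-d)})=o(\ell^{-d})$.

Outside the event in \eqref{eq:exit}, Lemma \ref{lem:weighted}(ii) gives $n(x,\gamma_t)\leq C\ell^2$ for all $x\in B(z,\ell)$ and all rational $t$. This extends to all $t\leq T$, because $n(x,\gamma_t)$ is lower semicontinuous in $t$. Now fix $\eps>0$ and let $\ell=\sqrt{\eps R}$. The set $\{|x|\leq R\}$ is covered by $C\eps^{-d}\ell^d$ balls of radius $\ell$. Hence $n\leq C\eps R$ on this set during $[0,T]$, with probability tending to one.
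\end{proof}

\subsection{Comparison with finite systems}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $(X^i,B^i)$ be a solution. Put $K=\eps R$, where $\eps>0$ will depend only on $d$, $V$ and $T$. Let $C_0=\sup|\nabla V|$, and let $\Pi$ be the projection of $\R^d$ onto the closed ball of radius $C_0K$. Define $Z^i_t=X^i_0$ if $|X^i_0|>R$, and otherwise
\[
\mathrm dZ^i_t=\Pi\,b\Big(Z^i_t,\sum_j\delta_{Z^j_t}\Big)\dd t+\sqrt2\dd B^i_t\;,\qquad Z^i_0=X^i_0\;.
\]
This is a finite system with a bounded, locally Lipschitz drift. So $Z$ is a measurable function of the initial positions and the Brownian motions. We show that for each $i$, $Z^i\to X^i$ uniformly on $[0,T]$ in probability as $R\to\infty$.

Let $\sigma_i$ be the first time at which $|X^i_t|\leq R$. Let $\Omega_R$ be the event that
\begin{align*}
n(x,\gamma_t)&\leq K&&\text{for }|x|\leq R,\ t\leq T\;,\\
\sqrt2\,|B^i_t-B^i_s|&\leq1+K(t-s)&&\text{for all $i$ and }\sigma_i\leq s\leq t\leq T\;.
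\end{align*}
Cutting time into intervals of length $1/(2K)$ shows that a Brownian motion violates the second inequality on $[0,T]$ with probability at most $C(1+KT)\mathrm e^{-cK}$. By Lemma \ref{lem:visits}, the expected number of $i$ with $\sigma_i\leq T$ is $O(R^d)$. The strong Markov property at $\sigma_i$ and Proposition \ref{prop:density} give $\P(\Omega_R)\to1$.

From now on we work on $\Omega_R$ and put $C_1=C_0+1$. Each $Z^i$ moves by at most $1+C_1K(t-s)$ during $[s,t]$. So does $X^i$, as long as it stays in $\{|x|\leq R\}$. For $\eps$ small and $R$ large we have $1+C_1KT\leq R/10$. Put
\[
q_i(t)=|X^i_t|\wedge|Z^i_t|\;,\qquad u_i(t)=|X^i_t-Z^i_t|\wedge1\;.
\]
Call $i$ \emph{inner} if $q_i(t)\leq R/2$ for some $t$. For an inner particle, $X^i$ and $Z^i$ stay in $B(0,R)$ during $[0,T]$. In particular $Z^i$ is not frozen, the drift of $X^i$ is unchanged by $\Pi$, and
\begin{align}\label{eq:qmove}
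|q_i(t)-q_i(s)|\leq1+C_1K|t-s|\;.
\end{align}

We claim that for inner $i$,
\begin{align}\label{eq:driftdiff}
\Big|\frac{\mathrm d}{\mathrm dt}(X^i_t-Z^i_t)\Big|~\leq~CKu^*\;,\qquad u^*=\sup\{u_j(t):q_j(t)\leq q_i(t)+r\}\;.
\end{align}
If $u^*\geq\frac12$, this holds because both drifts are bounded by $C_0K$. Let $u^*<\frac12$. Then $u_i<\frac12$, so every $j$ that interacts with $i$ in either system has $q_j\leq q_i+r$. For such $j$ we get $u_j<\frac12$, and hence $|X^j_t-X^i_t|<r$. There are at most $K$ such particles, and each contributes at most $2u^*\sup|\Hess V|$. This proves \eqref{eq:driftdiff}.

Let $\Theta(t)=\sup_i\mathrm e^{-q_i(t)}u_i(t)$. Then $u^*\leq\mathrm e^{q_i+r}\Theta$, and particles that are not inner contribute at most $\mathrm e^{-R/2}$ to $\Theta$. By \eqref{eq:qmove} and \eqref{eq:driftdiff},
\[
\Theta(t)\leq\mathrm e^{-R/2}+CK\int_0^t\mathrm e^{C_1K(t-s)}\Theta(s)\dd s\;.
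\]
Gronwall's lemma gives $\Theta(t)\leq\mathrm e^{-R/2+(C+C_1)\eps RT}$. This is at most $\mathrm e^{-R/4}$ if $\eps$ is small. Since $q_i\leq\sup_t|X^i_t|$, we obtain $Z^i\to X^i$.

So every solution is the limit of the same functions of its initial positions and Brownian motions. It is therefore strong and pathwise unique. If we relabel the particles by a fixed measurable enumeration of $\gamma_0$, the joint law of these data is determined by $P_0$. This gives uniqueness in law.

Consequently at most one curve starting at $P_0$ satisfies (SDE). By Theorem \ref{thm:main}, one curve satisfies (JKO), and each of the four properties implies (SDE). Hence they are equivalent. By Proposition \ref{prop:mm}, the whole scheme converges. Finally, \eqref{eq:mm} and \eqref{eq:debruijn} give
\[
\limsup_{\tau\to0}\cF\big(P^\tau_{\lceil t/\tau\rceil}\big)-\cF(P_t)+\frac12\int_0^t\big(|\partial^-\cF|^2-\cI\big)(P_s)\dd s\leq0\;.
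\]
Lower semicontinuity of $\cF$ and Proposition \ref{prop:slope} now yield the convergence of the free energies and the identity for the slope.
\end{proof}

\subsection{Limit points}

\begin{proof}[Proof of Corollary \ref{cor:longtime}]
By \eqref{eq:debruijn} and Lemma \ref{lem:compact}, the curve stays in a compact set and $\int_0^\infty\cI(P_t)\dd t<\infty$. Moreover,
\[
\cW^2(P_s,P_t)\leq(t-s)\int_s^\infty\cI(P_u)\dd u\qquad\text{for }s<t\;.
\]
Letting $t\to\infty$ and then $s\to\infty$ gives $\cW(P_0,P_t)=o(\sqrt t)$.

Let $P_{t_k}\to P$ with $t_k\to\infty$. Choose $s_k\in[t_k,t_k+1]$ with $\cI(P_{s_k})\to0$. Then $\cW(P_{t_k},P_{s_k})\to0$, so $P_{s_k}\to P$ by \eqref{eq:lip}. Hence $\cI(P)=0$, and the logarithmic derivative of $P$ is $b$.

This is the integration by parts characterization of canonical Gibbs measures from \cite{AKR98b}. We recall the argument. For $\theta\in C_c^\infty(\R^d;\R^d)$ and a cylinder function $f$, \eqref{eq:campbell} and \eqref{eq:ibp} give
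\[
\E_P\sum_{x\in\gamma}\big(\dv\theta(x)+b(x,\gamma)\cdot\theta(x)\big)f(\gamma-\delta_x)=0\;.
\]
So, given all other particles, a particle in a cube has a density proportional to $\exp(-\sum_{y\neq x}V(x-y))$. These positive one-particle conditional densities determine the joint law of the particles in the cube, given their number and the outside configuration. That law is the Boltzmann distribution.
\end{proof}

\section{Appendix}

{\bf Proof of Lemma \ref{lem:super}.}
We first construct an unlabelled process and then identify its particles. Put $L_tf=\Delta^\cs f+\sum_xa_t\cdot\nabla_xf$. Let $\mathcal M$ be the set of laws on $C([0,T];\cs)$ with marginals $P_t$ under which
\[
f(\gamma_t)-\int_0^tL_sf(\gamma_s)\dd s
\]
is a martingale for every cylinder function $f$. The lemma follows from three claims.

\begin{claim}\label{cl:exists}
$\mathcal M$ contains a translation invariant law.
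\end{claim}

\begin{claim}\label{cl:simple}
Under this law, almost surely $\gamma_t$ is simple for all $t$.
\end{claim}

\begin{claim}\label{cl:label}
Under this law, $\gamma_t=\sum_i\delta_{X^i_t}$ for a homogeneous diffusion with drift $a$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:exists}]
We use the superposition principle on $\R^\N$ from \cite[Ch.~7]{Tr14}; see also \cite{Tr16,LSZ}. It concerns a weakly continuous curve of probability measures $\mu_t$ on $\R^\N$ and an operator $\sum\beta_k\partial_k+\sum\alpha_{kl}\partial_k\partial_l$. The matrix $\alpha$ is symmetric and non-negative definite, and all coefficients are Borel and lie in $L^p(\mathrm dt\,\mu_t)$ for some $p>1$. Suppose that the curve solves the Fokker--Planck equation, tested with smooth functions of finitely many coordinates. Then the martingale problem has a solution with continuous paths and marginals $\mu_t$.

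Choose a sequence $(\psi_k)$ in $C_c^\infty$ such that every $\psi\in C_c^\infty$ is a $C^2$ limit of members with supports in a common ball. Include for each ball a non-negative function that equals one on it. Then $\gamma\mapsto(\gamma(\psi_k))_k$ is a homeomorphism of $\cs$ onto a closed subset of $\R^\N$. It turns \eqref{eq:fp} into a Fokker--Planck equation with
\[
\beta_k=\sum_{x\in\gamma}(\Delta\psi_k+a_t\cdot\nabla\psi_k)\;,\qquad\alpha_{kl}=\gamma(\nabla\psi_k\cdot\nabla\psi_l)\;.
\]
For a ball $B$ we have $\sum_{x\in B}|a|\leq\gamma(B)^{1/2}(\sum_{x\in B}|a|^2)^{1/2}$. Since $m_2(P_t)$ is bounded, all coefficients lie in $L^{4/3}$. So the superposition principle applies. The paths stay in the closed image of $\cs$, and the martingale property extends to all cylinder functions by approximation. Hence $\mathcal M\neq\emptyset$.

Under any law in $\mathcal M$, $\gamma_t(\psi_k)$ is a continuous semimartingale. The time derivatives of its finite variation part and of its quadratic variation have $L^{4/3}$ norms that depend only on $(P_t)$ and $a$. So these two processes are tight in $C([0,T])$, uniformly over $\mathcal M$, and therefore $\mathcal M$ is tight. It is closed, because $L_tf$ can be approximated by bounded continuous functions in $L^1$ of the fixed measure $\mathrm dt\,P_t(\mathrm d\gamma)$. It is also convex and preserved by translations. The Markov--Kakutani theorem gives a fixed point.
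\end{proof}

\begin{proof}[Proof of Claim \ref{cl:simple}]
Let $0\leq\theta\in C_c^\infty$ have support $S$, and let $\kappa=1+\operatorname{diam}(S)^2$. For $\eps\in[0,1]$ put
\[
g_\eps(x)=\log\frac\kappa{\eps+|x|^2}\;,\qquad G_\eps(\gamma)=\sum_{x\neq y}\theta(x)\theta(y)g_\eps(x-y)\geq0\;.
\]
It\^o's formula holds for polynomials in the variables $\gamma(\psi)$. It extends to $G_\eps$ for $\eps>0$, by approximating the kernel in $C^2$ by sums of products. Since $d\geq2$, we have $\Delta g_\eps\leq0$. Also $|\nabla g_\eps(x)|\leq2/|x|$ and $|\theta(y)\nabla\theta(x)-\theta(x)\nabla\theta(y)|\leq C|x-y|$. Hence
\[
\Delta^\cs G_\eps\leq CZ\;,\qquad Z(\gamma)=\sum_{x\neq y\in\gamma\cap S}\big(1+g_0(x-y)\big)\;.
\]
For each $k$, the variable $Z\mathbf 1_{\{\gamma(S)\leq k\}}$ has an exponential moment under $\pi$. Since $\cS(P_t)$ is bounded, the entropy inequality bounds its expectation under $P_t$ uniformly in $t$. By continuity of the paths, $\sup_t\gamma_t(S)<\infty$. So $\int_0^TZ(\gamma_t)\dd t<\infty$ almost surely.

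Let $F=\log(1+G_\eps)$. The martingale part $M$ of $F(\gamma_t)$ satisfies $\mathrm d[M]_t=2\sum|\nabla_xF|^2\dd t$. The drift is at most $CZ-\sum|\nabla_xF|^2+\sum a\cdot\nabla_xF$. Therefore
\[
F(\gamma_t)\leq\log(1+G_0(\gamma_0))+\int_0^T\Big(CZ+\frac12\sum_{x\in S}|a_s|^2\Big)\dd s+M_t-\tfrac14[M]_t\;.
\]
The first two terms are a.s.\ finite and do not depend on $\eps$. The supremum of $M-\frac14[M]$ exceeds $u$ with probability at most $\mathrm e^{-u/2}$. As $G_\eps\uparrow G_0$, we get $\sup_tG_0(\gamma_t)<\infty$ almost surely. So no multiple point ever occurs in $\{\theta>0\}$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:label}]
The path $(\gamma_t)$ is continuous and consists of simple configurations. Near each of its points, the set $\{(t,x):x\in\gamma_t\}$ is therefore the graph of a continuous function. Enumerate $\gamma_0$ measurably. Each of its points continues uniquely to an adapted trajectory $X^i$, and different trajectories never meet. A trajectory either exists on $[0,T]$, in which case we put $\tau_i=T$, or leaves every bounded set as $t$ increases to some $\tau_i\leq T$.

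At a stopping time before $\tau_i$, choose a rational ball around $X^i$ whose radius is comparable to the distance to the nearest other particle, capped at one. Do this so that the doubled ball contains no other particle. Until $X^i$ leaves the ball or another particle enters the doubled ball, $X^i_t=\gamma_t(\psi)$. Here $\psi$ is an $\R^d$-valued function from a countable family which is the identity on the ball and is supported in the doubled ball. By continuity, the successive stopping times obtained in this way do not accumulate before $\tau_i$. The martingale problem thus gives
\[
\mathrm dX^i_t=a_t(X^i_t,\gamma_t)\dd t+\sqrt2\dd B^i_t\qquad\text{on }[0,\tau_i)\;,
\]
where the $B^i$ are continuous local martingales with the covariations of independent Brownian motions. By the mass transport principle,
\[
\E\sum_{X^i_0\in Q}\int_0^{\tau_i}|a_t(X^i_t,\gamma_t)|^2\dd t~\leq~\int_0^T\norm{a_t}^2_{P_t}\dd t~<~\infty\;.
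\]
So the drift part of each $X^i$ stays bounded. The martingale part stays bounded because its quadratic variation does. Hence all trajectories exist on $[0,T]$, and the $B^i$ are independent Brownian motions by L\'evy's theorem.

The unordered family of trajectories is a covariant function of $(\gamma_t)$, so its law is translation invariant. By \eqref{eq:mtp}, $\sum_i\delta_{X^i_t}$ has intensity one. It is contained in $\gamma_t$, which also has intensity one. So the two agree almost surely at all rational times. A further particle of $\gamma_t$ at any time would persist on an interval, so they agree at all times.
\end{proof}

\end{document}
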